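\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\bu}{\bar{u}}
\newcommand{\hu}{\hat{u}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\tw}{\tilde{w}}
\newcommand{\tz}{\tilde{z}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}

\numberwithin{equation}{section}

\title[Blow-up for defocusing supercritical waves]{Blow-up for scalar, defocusing supercritical wave equations in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p>5$ we construct a smooth defocusing nonlinearity of size $|u|^p$ for which the real scalar wave equation in three space dimensions has a radial solution, with smooth compactly supported data, that blows up in finite time. The potential can be taken arbitrarily close to $|u|^{p+1}/(p+1)$ in relative uniform norm. It satisfies the structural hypotheses that give global regularity when $p\leq 5$. The proof builds an infinite cascade of focusing pulses. Each pulse is emitted when the solution goes down a tiny step of the potential, along a curve which is almost a light ray.
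\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
We study the Cauchy problem
\begin{equation}
\label{CP}
\left\{
\begin{gathered}
\partial_t^2u-\Delta u+f(u)=0,\quad x\in\RR^3,\\
(u,\partial_tu)_{\restriction t=0}=(u_0,u_1)\in C_c^\infty\times C_c^\infty,
\end{gathered}
\right.
\end{equation}
where $u$ is real-valued and $f$ is smooth and defocusing: $uf(u)\geq0$. With $F(u)=\int_0^uf$, the conserved energy $\int\frac12|\nabla_{t,x}u|^2+F(u)$ is a sum of nonnegative terms. Suppose that for large $|u|$,
\begin{equation}
\label{class}
|f^{(k)}(u)|\leq C_k|u|^{p-k}\quad(k\geq0),\qquad F(u)\geq c|u|^{p+1},\qquad uf(u)\geq4F(u).
\end{equation}
The last condition gives the Morawetz and dilation identities the good sign. If $p\leq5$, all solutions of \eqref{CP} are global and smooth: see \cite{Jo61,St88,Gr90,ShSt93} and \cite[Chapter V]{So08}. We are concerned with the supercritical range $p>5$, and we put
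$$a=\frac2{p-1}\in\Big(0,\frac12\Big).$$

For the pure power, the large data theory in this range is conditional. Kenig and Merle \cite{KeMe11} proved that radial solutions which stay bounded in the critical space $\dot H^{3/2-a}\times\dot H^{1/2-a}$ are global and scatter. Killip and Visan \cite{KiVi11} removed the symmetry for odd $p$. Duyckaerts, Kenig and Merle \cite{DuKeMe14} treated the radial focusing equation, and Duyckaerts and Roy \cite{DuRo17} showed that a bound along one sequence of times is enough. Behind these results lies the question whether the defocusing structure itself prevents blow-up when $p>5$ (see \cite{Bo00}). It does for a logarithmically supercritical radial equation \cite{Tao07}. We show here that under \eqref{class} it does not, for any $p>5$, even for radial solutions.

The closest earlier result is due to Tao \cite{Tao16}. For each $p>5$ he found a positive potential on $\RR^{40}$, homogeneous of degree $p+1$ at infinity, for which the corresponding \emph{system} blows up in dimension three. His proof prescribes the stress-energy tensor and then uses the Nash embedding theorem, which needs many components. For a single equation, blow-up is known in dimensions $d\geq4$. Following the work \cite{MRRS22} on the Schr\"odinger equation, complex-valued examples were obtained in \cite{SWZ24,BuCh24}. Real-valued examples were obtained by Cadiot, Ionescu and Palasek \cite{CIP26} for $(d,p)=(10,5)$, and by Shao, Wei and Zhang \cite{SWZ26} for $d\geq4$ and large odd $p$. As explained in \cite{SWZ26}, the imploding Euler profiles used there do not exist when $d=3$. To our knowledge, no scalar three-dimensional example satisfying \eqref{class} was known.

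\begin{theo}
\label{T:main}
Let $p>5$ and $0<\eps<1$. Let $f_0\in C^\infty(\RR)$ satisfy $uf_0(u)\geq0$, and $f_0(u)=|u|^{p-1}u$ for $|u|\geq1$. There exists $g\in C^\infty(\RR)$, vanishing on $[-1,1]$, with
\begin{equation}
\label{small}
|g^{(k)}(u)|\leq C_k|u|^{p-k},\qquad \Big|\int_0^ug\Big|\leq\eps|u|^{p+1},\qquad ug(u)\geq-\eps|u|^{p+1},
\end{equation}
and there exist radial data $(u_0,u_1)\in C_c^\infty\times C_c^\infty$, such that the solution of \eqref{CP} with $f=f_0+g$ has a finite maximal time of existence $T$. Moreover,
$$\sup_{|x|\leq T-t}|u(t,x)|\leq C(T-t)^{-a},\qquad\limsup_{t\to T}\,(T-t)^a|u(t,0)|>0.$$
\end{theo}

For small $\eps$, $f$ satisfies \eqref{class}, and even $uf\geq(p+1-O(\eps))F$ for large $|u|$. Thus the exponent $5$ in the classical regularity theorem is sharp. In particular, global regularity for $f(u)=u^7$ cannot be proved by an argument that is stable under the perturbations \eqref{small}. Theorem \ref{T:main} does not decide the case of the exact power: the constants $C_k$ are large, and our $f$ is neither monotone nor odd.

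The function $g$ is mainly a sequence of narrow spikes, so that $F$ has a tiny step at each amplitude scale. Suppose that $u$ goes down a step along a spacelike curve which is nearly tangent to an ingoing light ray. The energy released is then deposited in a thin ingoing pulse. If the slope of the curve in null coordinates behaves like an $n$-th power, a pulse of width $\theta$ can reach amplitude $\theta^{-\gamma}$, where $\gamma=n/(2n+2)$. To restart the process at scale $\theta$ we need amplitude $\theta^{-a}$. We can have $\gamma>a$ exactly when $p>5$. The high-order tangency is produced by a second, much milder bump in $f$, found by Abel inversion.

The idea of designing the nonlinearity comes from \cite{Tao16}. The accumulation of energy on a nearly null front is familiar from the physics of false vacuum decay \cite{Co77}. Blow-up through an iterated passage from one scale to the next was used for fluids in \cite{CoMa23}. None of the results of these papers is needed in the proof.

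Plan of the paper: in Section \ref{S:reduction} we reduce Theorem \ref{T:main} to one step of the cascade, Theorem \ref{T:step}. In Section \ref{S:curve} we construct the nearly null level curve. In Section \ref{S:pulse} we follow the pulse from its emission to the next scale.

\section{Reduction of the main theorem to one step}
\label{S:reduction}
For a radial function $u$ and $r=|x|$, let
$$\xi=\frac{t+r}2,\quad\eta=\frac{t-r}2,\qquad w=\partial_\xi(ru),\quad z=-\partial_\eta(ru).$$
We call the lines $\xi=\text{const}$ \emph{ingoing rays} and the lines $\eta=\text{const}$ \emph{outgoing rays}. The equation reads
\begin{equation}
\label{char}
\partial_\eta w=-rf(u),\qquad\partial_\xi z=rf(u).
\end{equation}
We have $w=z=u$ on the axis $r=0$, and
\begin{equation}
\label{mean}
ru_\xi=w-u,\qquad ru_\eta=u-z,\qquad u=\MMM w:=\frac1r\int_\eta^\xi w(\xi',\eta)\,d\xi'.
\end{equation}
Let $\TTT=\{0\leq\eta\leq\xi\leq7\}$. With $u=\MMM w$, the first equation of \eqref{char} is an ordinary differential equation in $\eta$ for $w(\cdot,\eta)$. Given $W\in C^\infty([0,7])$, it has a unique solution with $w(\cdot,0)=W$, which continues as long as $u$ is bounded. This $u$ is a smooth radial solution of the wave equation. We call it the solution with data $W$.

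Given $\kappa\in(0,1)$, a \emph{background} is a function $f\in C^\infty(\RR)$ such that
$$f(u)=\kappa|u|^{p-1}u\ \text{ if }|u|\geq\tfrac1{10},\qquad|f(u)|\leq1\ \text{ if }|u|\leq\tfrac1{10}.$$
No bound is imposed on the derivatives of $f$ near $0$, where the earlier steps of the cascade accumulate.

\begin{theo}
\label{T:step}
Let $p>5$ and $\eps>0$. There exist $\kappa\in(0,1)$, $\theta>0$ with $\theta^a\leq\frac1{20}$, $u_\flat\in(\frac12,1)$, constants $C_k$, and a nonempty set $\WWW\subset C^\infty([0,7];[\frac12,2])$ with the following property. For every background $f$ and every $W\in\WWW$, there exist $g\in C_c^\infty((u_\flat,2))$ and $\xi_*\in(5,7)$ such that:
\begin{enumerate}
\item $|g^{(k)}|\leq C_k$, $|g|\leq\theta^{-2}$, $g\geq-\eps\kappa$ and $\int|g|\leq\eps\kappa$;
\item the solution with nonlinearity $f+g$ and data $W$ exists on
$$\RRR=\TTT\cap\{\xi\leq\xi_*,\ \eta\leq\xi_*-7\theta\},$$
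and satisfies $-u_\flat\theta^{-a}<u<2$ there;
\item $W'(\xi):=-\theta^aw\big(\xi_*+\theta(\xi-7),\xi_*-7\theta\big)$ belongs to $\WWW$.
\end{enumerate}
\end{theo}

\begin{proof}[Proof of Theorem \ref{T:main}, assuming Theorem \ref{T:step}]
Take $W^0\in\WWW$, and $A_0\geq10$ so large that $f^0(u)=\kappa A_0^{-p}f_0(A_0u)$ is a background. Given $(f^j,W^j)$, Theorem \ref{T:step} provides $g_j$ and $W^{j+1}$. Put
$$f^{j+1}(u)=-\theta^{ap}(f^j+g_j)(-\theta^{-a}u).$$
Since $ap=2+a$ and $|g_j|\leq\theta^{-2}$, this is again a background. Let $A_j=\theta^{-aj}A_0$ and
$$g(u)=\kappa^{-1}\sum_{j\geq0}(-1)^jA_j^p\,g_j\big((-1)^ju/A_j\big).$$
The $j$-th term is supported in $A_j/2<|u|<2A_j$. Hence \eqref{small} holds with $C\eps$ in place of $\eps$, where $C$ depends only on $p$. This suffices.

Measure $u$ in the unit $(-1)^jA_j$ and lengths in the unit $L_j=\sqrt\kappa A_j^{-1/a}$, so that $L_{j+1}=\theta L_j$. On the interval $(-u_\flat\theta^{-a},2)$, the nonlinearity $f_0+g$ then becomes $f^j+g_j$. Place the triangle of step $j+1$ as the subset $\{\xi_*-7\theta\leq\eta\leq\xi\leq\xi_*\}$ of the triangle of step $j$. These triangles shrink to a point $(T,0)$ of the axis. By (2) and (3), the solutions on the successive regions $\RRR$ fit together. They give a smooth solution of $\partial_t^2u-\Delta u+(f_0+g)(u)=0$ in a truncated closed backward light cone with vertex $(T,0)$, the vertex excluded.

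In the $j$-th region, $|u|\leq CA_j$ and $T-t\leq CL_j$. At the earliest point of the $j$-th triangle, which is on the axis, $|u|\geq A_j/2$ and $T-t\geq L_j$. This gives both estimates of the theorem.

Translate time so that the base of the cone is at $t=0$, and extend the data on the base to radial $C_c^\infty$ functions. By finite speed of propagation, the solution of \eqref{CP} agrees with ours in the cone as long as it exists. Outside the cone $r\geq T-t$, and the energy gives the radial bound $|u|\leq Cr^{-1/2}$. So the solution stays bounded on compact subintervals of $[0,T)$, and its maximal time is $T$.
\end{proof}

\section{Construction of a nearly null level curve}
\label{S:curve}
Subsection \ref{SS:prelim} contains three tools. In Subsection \ref{SS:model} we choose a model solution and the shape of the pulse. In Subsection \ref{SS:tuning} we define $g$.

\subsection{Preliminaries}
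\label{SS:prelim}
\subsubsection{Propagation of regularity}
From the definition of $w$,
\begin{equation}
\label{deriv}
r\partial_\xi^ju=\partial_\xi^{j-1}w-j\partial_\xi^{j-1}u,\qquad\partial_\xi^ju=\int_0^1s^j(\partial_\xi^jw)(\eta+sr,\eta)\,ds.
\end{equation}
Similar identities relate $\partial_\eta^ju$ and $z$.

\begin{lemma}
\label{L:prop}
Consider a family of rays in a bounded region, along which $u$ and $f^{(j)}(u)$, $j\leq k$, are bounded. Bounds on $\partial_\xi^jw$, $0\leq j\leq k$, propagate along the ingoing rays. On the axis they give bounds on $\partial_\eta^jz$, $0\leq j\leq k$, and such bounds propagate along the outgoing rays. The new bounds are polynomial in the old ones. When rays reach the axis, the conclusion holds for a slightly smaller interval of rays.
\end{lemma}
\begin{proof}
We have $\partial_\eta\partial_\xi^jw=-\partial_\xi^j(rf(u))$. By the first identity in \eqref{deriv}, the right-hand side involves only $\partial_\xi^iw$ and $\partial_\xi^iu$ with $i<j$. Away from the axis, the same identity bounds $\partial_\xi^iu$ in terms of $w$ on the same ray. Near the axis, the second identity bounds it in terms of $w$ on nearby rays. We conclude by induction on $j$. Mixed derivatives are given by \eqref{char}. The argument for $z$ is the same, starting from $z=w$ on the axis.
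\end{proof}

\subsubsection{Transversal crossing of a small step}
\begin{lemma}
\label{L:born}
Let $\bu$ be a $C^1$ solution for a Lipschitz nonlinearity $f$. Assume $\partial_t\bu-|\nabla\bu|\geq c>0$ near a point where $\bu=s_0$. Let $g$ be supported in $[s_0,s_0+d]$, with $|g|\leq C\mu/d$. Let $u$ be the solution for $f+g$ that equals $\bu$ where $\bu\leq s_0$. If $\mu$ and $d$ are small, then in a fixed neighbourhood of the point,
$$|u-\bu|\lesssim\mu(\bu-s_0)_+,\qquad g(u)=0\ \text{ where }\bu\geq s_0+2d,$$
and the integral of $|g(u)|$ along each ray is $O(\mu)$.
\end{lemma}
\begin{proof}
As long as $|u-\bu|\leq\frac12(\bu-s_0)_+$, the function $g(u)$ is supported in $\{s_0\leq\bu\leq s_0+2d\}$. Each light ray meets this set in a segment of length $O(d)$. For the generators of the backward cone from a given point, this segment is at distance $O(\bu-s_0)$ from the vertex. By Kirchhoff's formula, $g(u)$ contributes $O(\mu(\bu-s_0))$ to $u-\bu$. The term $f(u)-f(\bu)$ is absorbed by Gronwall's lemma, and the bootstrap closes.
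\end{proof}

\subsubsection{Derivatives along level curves}
To cross a zone where $f$ has large derivatives, we use $u$ as the time variable. Assume $u_\xi u_\eta>0$, and let
$$P=|w-u|=r|u_\xi|,\quad Q=|u-z|=r|u_\eta|,\qquad X=\partial_\xi-\frac PQ\partial_\eta,\quad Y=-\frac QPX.$$
Then $X$ is $\partial_\xi$ in the coordinates $(u,\xi)$, and $Y$ is $\partial_\eta$ in the coordinates $(u,\eta)$. Along ingoing and outgoing rays respectively,
\begin{equation}
\label{hodo}
\frac{dw}{du}=\mp\frac{r^2f(u)}Q,\qquad\frac{dz}{du}=\pm\frac{r^2f(u)}P,
\end{equation}
with the upper signs if $u$ increases. Let $\ell,\ell'$ be lengths such that
\begin{equation}
\label{scales}
\ell P\approx\ell'Q,\qquad\ell+\ell'\lesssim r,
\end{equation}
and put
$$N_0=1,\qquad N_k=1+\max_{1\leq j\leq k}\Big(\frac{\ell^j|X^jw|}P+\frac{\ell'^j|Y^jz|}Q\Big).$$
Since $Xu=0$ and $Xr=1+P/Q$, induction on $j$ gives
\begin{equation}
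\label{coeff}
\ell^j\Big|X^j\frac{r^2}Q\Big|\lesssim N_j^C\frac{r^2}Q,\qquad\ell'^j\Big|Y^j\frac{r^2}P\Big|\lesssim N_j^C\frac{r^2}P.
\end{equation}
Suppose also that, at a given point, the derivatives of $f$ are bounded, $\ell P\lesssim r$, and $\tau:=r\ell'/P\lesssim1$. Replacing $\partial_\eta w$ and $\partial_\xi z$ by \eqref{char} whenever they occur, we get at this point
\begin{equation}
\label{convert}
\frac{\ell^j}P|X^jw-\partial_\xi^jw|+\frac{\ell'^j}Q|Y^jz-\partial_\eta^jz|\lesssim\tau N_{j-1}^C.
\end{equation}
Bounds on the two kinds of derivatives are then equivalent.

\begin{lemma}
\label{L:hodo}
Let $\Omega$ be a region where $u_\xi u_\eta>0$ and $u$ takes values in an interval $I$. Assume that both rays through any point of $\Omega$, followed backward, stay in $\Omega$ until they reach a fixed level curve, on which $N_k\leq N$. Assume that $\ell,\ell'$ are functions of $\xi$ satisfying \eqref{scales}, with $\ell'$ nonincreasing. Assume that $P$ is comparable to a constant on each ingoing ray, and $Q$ on each outgoing ray. Let
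$$\tau'=\sup_\Omega\frac{r^2}{PQ}\int_I|f|.$$
If $\tau'N^C$ is small, then $N_k\lesssim N$ in $\Omega$. Moreover, for $1\leq j\leq k$, $\ell^jX^jw$ varies by $O(\tau'N^CP)$ along each ingoing ray.
\end{lemma}
\begin{proof}
Apply $X^j$ and $Y^j$ to the two equations \eqref{hodo}. No derivative falls on $f(u)$. Integrating and using \eqref{coeff}, we find $\sup N_k\lesssim N+\tau'(\sup N_k)^C$. Here we used that $\ell'$ does not increase along outgoing rays. A continuity argument concludes.
\end{proof}

\subsection{The model solution and the shape of the pulse}
\label{SS:model}
We first find a solution which goes up through a level transversally, and comes back along a curve with a single null tangency.

\begin{lemma}
\label{L:model}
There is a smooth radial solution of $\partial_t^2U-\Delta U=-1$ on $\TTT$, with $U\leq-\frac13$ on $\{\eta=0\}$, with the following property. If $\bu$ is radial and close enough to $U$ in $C^2(\TTT)\cap C^3(\{r\geq1\})$, there is a point $(\bar\xi,\eta_*)$ near $(6,2)$, with $u_*:=\bu(\bar\xi,\eta_*)>-\frac1{10}$, such that:
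\begin{enumerate}
\item $\bu_\eta=\bu_{\eta\eta}=0$ and $\bu_{\eta\eta\eta}<0$ at this point.
\item The set $\{\bu=u_*\}$ consists of two curves $\Gamma_-\subset\{t<8\}$ and $\Gamma_+\subset\{t>8\}$ joining the axis to $\{\xi=7\}$. On $\Gamma_-$, $\bu_\xi$ and $\bu_\eta$ are positive. On $\Gamma_+$ they are negative, except for $\bu_\eta$ at $(\bar\xi,\eta_*)$.
\item On the ray $\eta=\eta_*$, $\bu$ reaches its maximum $u_m>u_*$ at a single point $\xi_m<\bar\xi$, where $\bu_{\xi\xi}<0<\bu_\eta$. The number $u_m$ is a regular value of $\bu$, and $\{\bu\geq u_m\}$ lies near $(6,2)$.
\end{enumerate}
All these properties hold with constants independent of $\bu$.
\end{lemma}
\begin{proof}
Take $b_0\in C_c^\infty(\RR)$ such that $|b_0'|$ has a unique maximum at $0$, with $b_0'(0)=1$ and $b_0'''(0)<0$, and such that $b_0(0)$ is a positive regular value of $b_0$. Let $b(y)=N^{-1}b_0(Ny)$. For large $N$, the function $b-\frac12b'^2$ has a unique, nondegenerate global minimum $-m$, at a point $y_*$. Moreover $-m<\min b$, $b'(y_*)>0$, and $b(y_*)$ is a positive regular value of $b$. Criticality gives $b''(y_*)=1$, and nondegeneracy gives $b'''(y_*)<0$.

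Consider $U_0(x,y)=-\frac12(x+y)^2+b(y)$. Its level set $\{U_0=-m\}$ consists of the two curves $x+y=\pm\sqrt{2(b+m)}$. On them,
$$\partial_xU_0=\mp\sqrt{2(b+m)},\qquad\partial_yU_0=b'\mp\sqrt{2(b+m)}.$$
Since $b'^2\leq2(b+m)$, with equality only at $y_*$, the function $U_0$ has the analogues of (1) and (2). It has the analogue of (3) with $u_m=b(y_*)$. Now put
$$U=-\frac12(t-8)^2+\frac{4\lambda_0^2}r\Big[b\Big(\frac{\eta-2}{\lambda_0}\Big)-b\Big(\frac{\xi-2}{\lambda_0}\Big)\Big].$$
The second term is a smooth free wave of size $O(\lambda_0)$. For $t$ near $8$ it is supported within $O(\lambda_0)$ of the ray $\eta=2$. As $\lambda_0\to0$, $\lambda_0^{-2}U(6+\lambda_0x,2+\lambda_0y)\to U_0$ in $C^\infty_{\rm loc}$. We fix $\lambda_0$ small.

It remains to see that the properties are stable. The map $(\xi,\eta)\mapsto(\bu_\eta,\bu_{\eta\eta})$ has a nondegenerate zero, because $\bu_{\xi\eta}\neq0$ and $\bu_{\eta\eta\eta}\neq0$. This zero persists. Along the level curve through it, $\bu_\eta$ has a double zero with negative second derivative. The other conditions are open.
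\end{proof}

Let $W_1=\partial_\xi(rU)(\cdot,0)$. Our pulses will be described by a polynomial $\Pi$ of odd degree $n+1$, with $\Pi(0)=0$ and $\Pi'>0$ on $\RR$. Define $V$ on $(-\infty,7]$ by
\begin{equation}
\label{defV}
V\big(7-\Pi(y)\big)=\Pi'(y)^{-1/2},\quad y\geq0,\qquad\text{and put}\quad\gamma=\frac n{2n+2}.
\end{equation}
Then $V(7-x)\approx(1+x)^{-\gamma}$, $|V'(7-x)|\lesssim(1+x)^{-\gamma-1}$, and $x^\gamma V(7-x)$ has a positive limit $C_\infty$ as $x\to\infty$.

\begin{lemma}
\label{L:incoming}
There is $C_0$ such that, for every small $\kappa>0$, one can choose $\Pi$ with $\gamma>\max(a,\frac25)$ so that the following holds. If $|\omega-1|\leq\kappa^2$, the problem
$$w^\omega(\xi,\eta)=\omega V(\xi)-\kappa\int_{-\infty}^\eta r\,(u^\omega)^p\,d\eta',\qquad u^\omega=\MMM w^\omega,$$
has a solution on $\{\eta\leq0,\ \eta\leq\xi\leq7\}$, with $\frac12\MMM V\leq u^\omega\leq\omega\MMM V$ and
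$$u^\omega\leq1-\frac\kappa4,\qquad\|w^\omega(\cdot,0)-1-\kappa W_1\|_{C^2([0,7])}\leq C_0\kappa^2.$$
\end{lemma}
\begin{proof}
Fix $a'\in(a,\frac12)$. Let $V^\flat$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[0,7]$, and strictly in between on $(-2,0)$. Let $I(\xi)=\int_{-\infty}^0r(\MMM V^\flat)^p\,d\eta$. Let $V_1$ be smooth, supported in $[-1,7]$, and equal to $W_1+I$ on $[0,7]$. Put $V^0=V^\flat+\kappa V_1$.

\EMPH{Step 1: choice of $\Pi$}
We claim that $\Pi$ can be chosen with $n$ arbitrarily large, so that $V$ is comparable to a nondecreasing function (with an absolute constant) and
\begin{equation}
\label{approx}
\sup_{\xi\leq7}\,(1+|\xi|)^{a'}|V-V^0|+\|V-V^0\|_{C^2([-1,7])}\leq\kappa^2.
\end{equation}
Let $y(\xi)=\int_\xi^7(V^0)^2$ and $\pi^0(y(\xi))=V^0(\xi)^{-2}$. The function $\pi^0$ is defined on a bounded interval $[0,y_\infty)$, and increases to $\infty$ near $y_\infty$. Given a large $K$, let $\pi^0(y_K)=K$. Extend $\pi^0|_{[0,y_K]}$ to a smooth positive function on $\RR$, with values in $[K,2K]$ for $y\geq y_K$. Let $L=y_\infty+2$, and approximate this function in $C^2([-L,L])$ by a polynomial. Add $(y/(L-1))^n$, with $n$ even and very large, and call the sum $\Pi'$.

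Then $\Pi'>0$ on $\RR$, and $\Pi'$ is comparable to a nondecreasing function on $[0,\infty)$. On $[0,y_K]$ it is as close as we wish to $\pi^0$. For $y\geq y_K$ we have $\Pi'\gtrsim K\max(1,y/L)^n$ and $\Pi\lesssim y\Pi'$. Hence there
$$(1+|\xi|)^{2a'}V^2\lesssim y^{2a'}(\Pi')^{2a'-1}\lesssim K^{2a'-1}.$$
Taking $K$ large proves the claim.

\EMPH{Step 2: the integral equation}
The constants in this step do not depend on $\kappa$ or $\Pi$. We have $\MMM V\lesssim(1+|\eta|)^{-a'}$ and $a'(p-1)>2$. Also $\MMM V(\xi',\eta')\lesssim\MMM V(\xi,\eta)$ when $\xi'\leq\xi$ and $\eta'\leq\eta$. So for small $\kappa$ the iteration preserves the inequalities $\frac12\MMM V\leq u\leq\omega\MMM V$, and contracts in the norm $\sup(1+|\eta|)^{a'}|u|$.

By \eqref{approx}, $u^\omega=\MMM V^\flat+\kappa u^1+O(\kappa^2)$, where $u^1$ is bounded, continuous and independent of $\kappa$. On $\{\eta=0\}$, $u^1=U\leq-\frac13$. Since $\MMM V^\flat\leq1$, with equality only on $\{\eta=0\}$, we get $u^\omega\leq1-\kappa/4$.

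Finally, \eqref{deriv} gives $\partial_\xi^j(u^\omega-\MMM V^\flat)=O(\kappa(1+|\eta|)^{-1})$ for $j=1,2$ and $\xi\in[0,7]$. Therefore $\int_{-\infty}^0r(u^\omega)^p\,d\eta=I+O(\kappa)$ in $C^2([0,7])$, which is the last estimate.
\end{proof}

\subsection{Definition of $g$ and tuning of the level curve}
\label{SS:tuning}
Let $\Lambda=|\log\theta|$ and $H=e^{\sqrt\Lambda}$. For small $\theta$, powers of $\Lambda$ are less than $H$, and powers of $H$ are less than any negative power of $\theta$. Let $u_\flat=1-\kappa/5$, and let $\WWW$ be the set of smooth $W$ such that
\begin{equation}
\label{defW}
\|W-1-\kappa W_1\|_{C^2}\leq2C_0\kappa^2,\qquad\|W\|_{C^n}\leq B,\qquad\|W\|_{C^{n+1}}\leq H.
\end{equation}
The parameters are chosen in the following order: $\kappa$ small; $\Pi$ by Lemma \ref{L:incoming}; $B$ large, depending only on $\kappa$ and $\Pi$ (see the end of Section \ref{S:pulse}); a small number $\lambda$; and finally $\theta$ small. In particular $1+\kappa W_1\in\WWW$. All estimates are uniform in $f$ and $W$. Constants are independent of $\theta$, and a subscript $\lambda$ indicates that they may depend on $\lambda$.

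Let $f$ be a background and $W\in\WWW$. Let $\bu$ be the solution on $\TTT$ with nonlinearity $f$ and data $W$. By \eqref{char} and \eqref{deriv}, $\bu=1+\kappa U+O(\kappa^2)$ in the norms of Lemma \ref{L:model}. So, for $\kappa$ small, $\bu$ has properties (1)--(3) of that lemma, with $u_*>1-\kappa/10$. We keep their notation.

The curve $\Gamma_+$ is a graph $\xi=\bar\Xi(\eta)$, with $-\bar\Xi'\sim c_1(\eta-\eta_*)^2$ near $\eta_*$ and $c_1\approx1$. Let $\pi_n$ be the leading coefficient of $\Pi'$, and let $\bar r=\bar\xi-\eta_*$. Define $h$, $\mu$ and $r_1$ by
\begin{equation}
\label{param}
c_1h^{n+1}=\pi_n\lambda^{n-2}\theta,\qquad\mu=\frac{\theta^{1-2a}}{2\bar r^2h},\qquad r_1=\theta^{1-a/\gamma}.
\end{equation}
Then $\mu\approx_\lambda r_1^{2\gamma}$. Since $\gamma>a$, both $r_1$ and $\mu$ are bounded by positive powers of $\theta$. Fix $G\in C_c^\infty((0,1))$ with $G\geq0$ and $\int G=1$. The step is
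$$g_0(u)=\mu\theta^{-2}G\big((u_*-u)/\theta^2\big).$$
We call $[u_*-\theta^2,u_*]$ the \emph{window}. We shall take $g=g_0+\psi$, with $\psi$ given by the next proposition. In it, the step acts only on the way up.

\begin{prop}
\label{P:tuning}
There is $\psi$, supported within $O(\lambda)$ of $u_m$, with $|\psi^{(k)}|\leq C_k\lambda^{3/2-k}$, such that the solution $\tu$ on $\TTT$, with data $W$, of
$$\partial_t^2\tu-\Delta\tu+(f+\psi)(\tu)+\mathbf 1_{\{t<8\}}\,g_0(\tu)=0$$
has the following properties.
\begin{enumerate}
\item $\tu,\tw,\tz$ differ from $\bu,\bar w,\bar z$ by $O(\lambda^{3/2})$, and $|\partial_\xi\tw|\leq C_\lambda$ for $\xi\geq5$, $t\geq8$.
\item The set $\{\tu=u_*,\ t>8\}$ is a graph $\Gamma=\{\xi=\Xi(\eta)\}$. Near $\Gamma$, $\tu$ is close to $\bu$ in $C^1$. On $\Gamma$,
$$-\Xi'(\eta)\approx_\lambda(h+|\eta-\eta_*|)^n.$$
\item With $\xi_*=\Xi(\eta_*)$, we have
$$\Xi(\eta)=\xi_*-\theta\,\Pi\big((\eta-\eta_*)/h\big)+E(\eta),$$
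where $E^{(j)}(\eta_*)=0$ for $j\leq n+1$. Near $\eta_*$, $\|E\|_{C^{n+2}}+\|\tw|_\Gamma\|_{C^{n+1}}\leq H^C$.
\end{enumerate}
\end{prop}
\begin{proof}
\EMPH{Step 1: the way up}
Let $\hu$ be the solution with $\psi=0$. Lemma \ref{L:born} applies along $\Gamma_-$. With \eqref{char}, \eqref{mean} and Gronwall's lemma, it gives
$$|\hu-\bu|+|\hat w-\bar w|+|\hat z-\bar z|\lesssim\mu\quad\text{on }\TTT.$$
The functions $\bar w,\bar z$ are $O(1)$ in $C^n$ and $O(H^C)$ in $C^{n+1}$. Where $r\geq c>0$, we cross the window by \eqref{convert} and Lemma \ref{L:hodo}, with $\ell=\ell'=1$ and $\tau'\lesssim\mu$. We then apply Lemma \ref{L:prop}. Thus $\hat w$ and $\hat z$ obey the same bounds, after the crossing, on the ingoing and outgoing rays respectively that cross $\Gamma_-$ at $r\geq c$. Every ingoing ray that comes near $\Gamma_+$ is of this kind. By interpolation, as $\theta\to0$, $\hu-\bu\to0$ in $C^1$ near $\Gamma_+$ and in $C^3$ near $(\bar\xi,\eta_*)$.

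\EMPH{Step 2: Abel inversion}
Let
$$\AAA\Psi(y)=\int_\RR\Psi(y-x^2)\,dx=\int_{-\infty}^y\frac{\Psi(s)}{\sqrt{y-s}}\,ds.$$
Then $\AAA^2\chi'=\pi\chi$ for $\chi\in C_c^\infty$. Choose $\chi\in C_c^\infty$ such that $y^2+\chi$ is positive for $y\neq0$ and equals $y^n$ on an interval $[-y_1,y_1]$. For small $\cc\in\RR^{n+1}$, let $\chi_\cc=\chi+\chi_0\sum_{i=0}^n\cc_iy^i$, where $\chi_0\in C_c^\infty$ equals $1$ on that interval.

The function $\pi^{-1}\AAA\chi_\cc'$ vanishes near $-\infty$ and is $O(s^{-3/2})$ at $+\infty$. Cut it off smoothly for $s\geq L_1$, and call the result $\Psi_\cc$. Then $\AAA\Psi_\cc=\chi_\cc$ for $y\leq L_1$, and $\AAA\Psi_\cc$ is bounded independently of $L_1$. For $L_1$ large and $\cc$ small,
\begin{equation}
\label{abel}
y^2+\AAA\Psi_\cc=y^n+\sum_{i=0}^n\cc_iy^i\ \text{ for }|y|\leq y_1,\qquad y^2+\AAA\Psi_\cc\gtrsim y^2\ \text{ for }|y|\geq y_1.
\end{equation}
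With $\beta=\bu_\eta(\xi_m,\eta_*)$, and a constant $c_2\approx1$ to be fixed below, we put
$$\psi(u)=c_2\lambda^{3/2}\Psi_\cc\Big(\frac{u-u_m}{\beta\lambda}\Big).$$

\EMPH{Step 3: the effect of $\psi$}
Since $|\psi|\lesssim\lambda^{3/2}$, assertion (1) follows from Gronwall's lemma and Lemma \ref{L:prop}. The bump acts only near $(6,2)$, so $\tu=\hu$ near the point where $\Gamma_+$ meets the axis. Hence $\tu$ is $C^1$-close to $\bu$ near $\Gamma_+$, and $\Gamma$ is a graph.

As $u_m$ is a regular value, $\psi(\tu)$ is supported in a set of area $O(\lambda)$. Integrating \eqref{char} twice gives $r(\tu-\hu)=O(\lambda^{5/2})$. As $\bu_{\xi\xi}<0$ near $(\xi_m,\eta_*)$, an outgoing ray near $\eta_*$ meets this set in length $O(\lambda^{1/2})$. So $\tz-\hat z=O(\lambda^2)$ on such rays. It follows that $-\Xi'=Q/P$ is comparable to $(\eta-\eta_*)^2$ for $|\eta-\eta_*|\geq L\lambda$, if $L$ is large and fixed.

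Let now $\eta=\eta_*+\lambda y$ with $|y|\leq L$. Differentiate the second equation of \eqref{char}. By induction on $k\leq n$,
\begin{equation}
\label{bornz}
\partial_\eta^k(\tz-\hat z)=\int r\,\psi^{(k)}(\tu)\,\tu_\eta^k\,d\xi+O(\lambda^{5/2-k})=O(\lambda^{2-k}).
\end{equation}
Indeed, the lower orders give $\partial_\eta^i(\tu-\hu)=O(\lambda^{3-i})$ for $1\leq i\leq k$. Thus $\partial_\eta^i\tu=O(\lambda^{2-i})$ for $i\geq2$, and each remaining term of the chain rule gains at least a factor $\lambda^{1/2}$.

Put $\xi=\xi_m+\sqrt\lambda\,x$ in the integral, and let first $\theta\to0$, then $\lambda\to0$. The quantity $(\tu-u_m)/(\beta\lambda)$ tends to $y-\beta'x^2$, where $\beta'=-\bu_{\xi\xi}(\xi_m,\eta_*)/(2\beta)>0$. So, past the bump, $\lambda^{-2}(\tz-\hat z)$ tends in $C^n_y$ to $c_2(\xi_m-\eta_*)\beta'^{-1/2}\AAA\Psi_\cc$. We fix $c_2$ so that this limit is $c_1\bar P\AAA\Psi_\cc$, where $\bar P=\bar r|\bu_\xi(\bar\xi,\eta_*)|$.

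The same induction along ingoing rays gives the crude bound $\partial_\xi^k\tw=O(1+\lambda^{3/2-k})$. Use the variables $\xi=\bar\xi+\lambda^2x$ and $y$. By Step 1 and \eqref{char}, on bounded sets and in $C^n$, the function $u_*-\tw$ tends to $\bar P$, and $\lambda^{-2}(\tz-u_*)$ tends to $\bar rf(u_*)x+c_1\bar P(y^2+\AAA\Psi_\cc)$. In these variables $\Gamma$ satisfies $x=O(\lambda^{1/2})$ at $y=0$, and
$$\frac{dx}{dy}=-\lambda\,\frac{\lambda^{-2}(\tz-u_*)}{u_*-\tw}.$$
So $x\to0$ in $C^{n+1}$ along $\Gamma$. We conclude that, uniformly in $\cc$,
\begin{equation}
\label{limitq}
q(y):=-\frac{\Xi'(\eta_*+\lambda y)}{c_1\lambda^2}\longrightarrow y^2+\AAA\Psi_\cc(y)\quad\text{in }C^n([-L,L]).
\end{equation}

\EMPH{Step 4: choice of $\cc$}
By \eqref{param}, $q_0(y)=\frac\theta{c_1\lambda^2h}\Pi'(\lambda y/h)$ is a monic polynomial of degree $n$. It tends to $y^n$ as $\theta\to0$, and $q_0\approx(h/\lambda+|y|)^n$. Fix a small ball of parameters $\cc$. By \eqref{abel} and \eqref{limitq}, the map sending $\cc$ to the Taylor coefficients of $q-q_0$ at $0$, up to order $n$, is continuous and uniformly close to the identity. By Brouwer's theorem it vanishes at some $\cc$, which we fix.

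On $[-y_1,y_1]$, the $n$-th derivative of $q-q_0$ is as small as we wish, provided the ball is small. Hence $|q-q_0|\leq\frac12q_0$ there. For $y_1\leq|y|\leq L$ we have $q\approx1$. This proves (2), and the vanishing of the derivatives of $E$. By Step 1 and Lemma \ref{L:prop}, $\tw$ and $\tz$ are $O(H^C)$ in $C^{n+1}$ near $(\xi_*,\eta_*)$. Since $\Xi'=-Q/P$, the bounds in (3) follow.
\end{proof}

The function $g=g_0+\psi$ is supported in $(u_\flat,2)$. It satisfies $g\geq-C\lambda^{3/2}$ and $\int|g|\leq\mu+C\lambda^{5/2}$. Thus assertion (1) of Theorem \ref{T:step} holds when $\lambda$ and then $\theta$ are small.

\section{Emission and focusing of the pulse}
\label{S:pulse}
We now prove assertions (2) and (3) of Theorem \ref{T:step}. Let $u$ be the solution with nonlinearity $f+g$ and data $W$, considered for $\xi\leq\xi_*$. The curve $\Gamma$ is spacelike, so $u=\tu$ in its past. We derive a priori estimates in its future. They show in particular that $u$ exists on $\RRR$. Put
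$$\ell=\theta+\xi_*-\xi,\quad\rho=\theta+\xi_*-\eta,\qquad S=1+\Big(\frac{r_1}\ell\Big)^\gamma,\quad R=1+\Big(\frac{r_1}\rho\Big)^\gamma,$$
and note that $(r_1/\theta)^\gamma=\theta^{-a}$. The variables of the next step are given by
\begin{gather*}
\xi=\xi_*+\theta(\xi'-7),\qquad\eta=\xi_*+\theta(\eta'-7),\\
u'=-\theta^au,\qquad w'=-\theta^aw.
\end{gather*}
Let $P_*\approx1$ be the value of $P$ at $(\xi_*,\eta_*)$, and let $\omega=(\xi_*-\eta_*)/\bar r$. For small $\lambda$, $|\omega-1|\leq\kappa^2$. In this section, constants without the subscript $\lambda$ are also independent of $B$, and $o(1)$ refers to $\theta\to0$.

\subsection{Going down the step}
\begin{lemma}
\label{L:down}
Each ingoing ray crosses the window just after $\Gamma$. Let $\sigma(\xi)=\int rg_0(u)\,d\eta$, the integral being taken over this crossing.
\begin{enumerate}
\item We have $0\leq\sigma\leq C_\lambda(r_1/\ell)^{2\gamma}$.
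\item For $\ell\leq r_1^{1/2}$,
$$\sigma+P_*=(1+O(\theta^c))\big(P_*^2+\omega^2\theta^{-2a}V(\xi')^2\big)^{1/2}.$$
\item At the exit of the window, $\ell^j|\partial_\xi^jw|\leq\Lambda^CS$ for $\ell\leq r_1^{1/2}$ and $j\leq n+1$. Moreover $\ell^j|\partial_\xi^jw|\leq CS$ for $\ell\leq10\theta$ and $j\leq n$.
\end{enumerate}
\end{lemma}
\begin{proof}
\EMPH{Step 1: a rough bound}
Near the axis, Lemma \ref{L:born} applied to $-u$ gives $\sigma\lesssim_\lambda\mu$. Elsewhere, let $s=u_*-u\in[0,\theta^2]$, and let $f_*=f+g_0$, which is positive on the window. By \eqref{hodo}, along ingoing and outgoing rays respectively,
\begin{equation}
\label{PQ}
\frac{dP}{ds}=\frac{r^2f_*}Q-1,\qquad\frac{dQ}{ds}=\frac{r^2f_*}P+1.
\end{equation}
On $\Gamma$, let $\ell'=h+|\eta-\eta_*|$. By Proposition \ref{P:tuning}, we have there $P\approx_\lambda1$, $Q\approx_\lambda\ell'^n$ and $\ell\approx_\lambda\ell'^{n+1}$. By \eqref{PQ}, the lower bounds on $P$ and $Q$ persist in the window. During the crossing, $\xi$ therefore varies by $O_\lambda(\theta^2)$ along outgoing rays, and $\eta$ by $O_\lambda(\theta^2\ell'^{-n})$ along ingoing rays. Since $\ell\geq\theta$, the past of an exit point, within the window, has size
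\begin{equation}
\label{tiny}
O_\lambda(\theta\ell)\times O_\lambda(\theta\ell').
\end{equation}
Thus $\sigma=\int r^2g_0Q^{-1}\,ds\lesssim_\lambda\mu\ell'^{-n}$, which is (1).

\EMPH{Step 2: the size of the pulse}
Let $\ell\leq r_1^{1/2}$, so that $\ell'\leq\theta^c$. We work in the set \eqref{tiny}. Let $P_0,Q_0,r_0$ be the values of $P,Q,r$ at one of its points on $\Gamma$. Freeze $\ell$, and adjust $\ell'$ by a bounded factor so that $\ell P_0=\ell'Q_0$. Put
$$\alpha=\log P,\quad\beta=\log Q,\quad\Theta=\frac{r^2f_*}{PQ}\geq0,\quad\varrho=\frac{\ell P}{\ell'Q},$$
$$\alpha_j=\ell^jX^j\alpha,\qquad\beta_j=(-\ell')^jY^j\beta.$$
On $\Gamma$ we have $Q=|\Xi'|P$. By Proposition \ref{P:tuning}(3) and $H^C\ell'=o(1)$, the quantities $\alpha_j,\beta_j$ are $O_\lambda(1)$ on $\Gamma$ for $1\leq j\leq n+1$. Equations \eqref{PQ} become
\begin{equation}
\label{alphabeta}
\frac{d\alpha}{ds}=\Theta-e^{-\alpha},\qquad\frac{d\beta}{ds}=\Theta+e^{-\beta},
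\end{equation}
and the last terms are $O_\lambda(1/\ell)$.

Let $(\alpha^0,\beta^0)(s)$ solve \eqref{alphabeta} without these last terms, with $r=r_0$ and data $(\log P_0,\log Q_0)$. Then $\alpha^0-\beta^0$ is constant, and
$$e^{2\alpha^0(s)}=P_0^2+2r_0^2\,\frac{P_0}{Q_0}\int_0^sf_*.$$
The corresponding $\Theta^0$ satisfies $\int\Theta^0\,ds\lesssim_\lambda\Lambda$. The differences $d_1=\alpha-\alpha^0$ and $d_2=\beta-\beta^0$ are $O_\lambda(\theta)$ on $\Gamma$. Along its own ray, each satisfies
$$\frac{dd_i}{ds}=\Theta^0\big(e^{-d_1-d_2+O_\lambda(\theta)}-1\big)+O_\lambda(1/\ell).$$
Consider the maximum of $|d_1|$ and $|d_2|$ on a level curve. Where it is attained by $|d_i|$, we have $d_i(d_1+d_2)\geq0$, so the main term does not increase it. Hence $|d_1|+|d_2|\lesssim_\lambda\theta\Lambda$. In particular $\varrho=1+O_\lambda(\theta\Lambda)$, and $\Theta\approx\Theta^0$.

Now $\int f_*\,ds=\mu+O(\theta^2)$ and $P_0/Q_0=1/|\Xi'|$. With $y=(\eta-\eta_*)/h$, we have on $\Gamma$, up to factors $1+O(\theta^c)$,
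$$|\Xi'|=\frac\theta h\Pi'(y),\quad\xi_*-\xi=\theta\Pi(y),\quad P_0=P_*,\quad r_0=\omega\bar r.$$
By \eqref{defV} and \eqref{param}, the value of $P$ at the exit is the right-hand side of (2). By \eqref{PQ}, this value is $P_0+\sigma+O_\lambda(\theta)$. This proves (2).

\EMPH{Step 3: derivatives}
Let $M_0=1$, and let $M_j(s)$ be the maximum of $1$ and of all $|\alpha_i|,|\beta_i|$, $1\leq i\leq j$, on the level curve $s$. Differentiate \eqref{alphabeta}, using $\ell X=-\varrho\ell'Y$ and $Xf_*(u)=0$. This gives
\begin{align*}
\frac{d\alpha_j}{ds}&=-\Theta(\alpha_j+\varrho^j\beta_j)+O_\lambda\big(\ell^{-1}M_j+(\Theta+\ell^{-1})M_{j-1}^C\big),\\
\frac{d\beta_j}{ds}&=-\Theta(\beta_j+\varrho^{-j}\alpha_j)+O_\lambda\big(\ell^{-1}M_j+(\Theta+\ell^{-1})M_{j-1}^C\big).
\end{align*}
The maximum principle of Step 2 applies again, up to an error $O_\lambda(\theta\Lambda\Theta^0M_j)$. Since $\int(\theta\Lambda\Theta^0+\ell^{-1})\,ds=o(1)$, induction on $j$ gives $M_{n+1}\leq\Lambda^C$.

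At the exit, $P\approx S$ and $X^jw=-X^jP$. We may apply \eqref{convert} there, with $\tau\lesssim_\lambda\theta^c$. This proves the first part of (3). For $\ell\leq10\theta$, consider $\theta^aP$ on the exit curve as a function of $\xi'$. It is $O(\Lambda^C)$ in $C^{n+1}$, and differs from $\omega V$ by $O(\theta^c)$. By interpolation it differs from $\omega V$ by $o(1)$ in $C^n$. With \eqref{convert}, this proves the second part.
\end{proof}

\subsection{Convergence to the incoming solution}
By Lemma \ref{L:down} and the bounds on $V$,
\begin{equation}
\label{meansigma}
\MMM\sigma\leq C(r_1/\rho)^\gamma\ \text{ everywhere},\qquad\MMM\sigma\geq c(r_1/\rho)^\gamma-C\ \text{ if }\rho\leq r_1^{1/2}.
\end{equation}
In the future of $\Gamma$, define $e$ by $w=\tw-\sigma+e$. Inside the window, $\sigma$ stands here for the part of its integral that has already been travelled. Let $\nu=\gamma(p-1)-2>0$.

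\begin{lemma}
\label{L:sup}
The solution exists on $\RRR$ and does not return to the window after the crossing of Lemma \ref{L:down}. In the future of $\Gamma$,
\begin{equation}
\label{bounde}
|e|\leq C_\lambda r_1^\gamma+C(r_1/\rho)^\gamma(\theta/\rho)^\nu,\qquad|u|\leq CR,
\end{equation}
and $u\leq-cR$ when $\rho\leq cr_1$. On bounded sets of $(\xi',\eta')$, $w'-w^\omega\to0$ uniformly. Finally, $-u_\flat\theta^{-a}<u<2$ on $\RRR$.
\end{lemma}
\begin{proof}
\EMPH{Step 1: the region $\rho\geq L\theta$}
Here $L$ is a large constant. Assume, as a bootstrap hypothesis, that $|e|\leq R$ and that $u$ has not returned to the window. Then $|u|\leq CR$, and
$$\partial_\eta e=-r\big(f(u)-f(\tu)\big),\qquad u-\tu=\MMM(e-\sigma).$$
For $\rho\geq r_1^{1/2}$, \eqref{meansigma} and Gronwall's lemma give $|e|\lesssim_\lambda r_1^\gamma$ and $u-\tu=o(1)$. In this range $u\geq\frac12$, where $f$ is Lipschitz. For $\rho\leq r_1^{1/2}$ we only use $|f(u)|+|f(\tu)|\leq CR^p$. We have $\gamma p>2$ and $r_1^{\gamma(p-1)}=\theta^\nu$. Therefore
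$$\int_\rho^{r_1^{1/2}}\rho_1\Big(1+\Big(\frac{r_1}{\rho_1}\Big)^{\gamma p}\Big)d\rho_1\lesssim r_1+\Big(\frac{r_1}\rho\Big)^\gamma\Big(\frac\theta\rho\Big)^\nu.$$
This proves \eqref{bounde}, and improves the hypothesis on $e$ if $L$ is large. With \eqref{meansigma}, it gives $u\leq-cR$ for $\rho\leq cr_1$.

For $\rho\geq cr_1$ we have $e=o(1)$, so $u\leq\tu+o(1)$. A return to the window could thus only occur close to $\Gamma$. Near the axis this is excluded by Lemma \ref{L:born}. Elsewhere near $\Gamma$,
$$ru_\xi=w-u\leq\tw-\tu+o(1)<0,$$
so $u$ decreases along outgoing rays and cannot return. The bootstrap closes.

\EMPH{Step 2: the region $\rho\leq L\theta$}
In the new variables, the nonlinearity $f+g$ differs from $\kappa|u'|^{p-1}u'$ by $O(\theta^a)$, uniformly. Let $L'\geq L$. On the ray $\rho=L'\theta$, Lemma \ref{L:down}(2) and \eqref{bounde} give
$$|w'-\omega V|\leq CL'^{-\gamma}+o(1).$$
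The same bound holds for $w^\omega-\omega V$. Both $u'$ and $u^\omega$ are $O((1+|\eta'|)^{-\gamma})$: for $u'$, this follows from Step 1 when $\rho\geq L\theta$, and holds afterwards as long as $u'$ is close to $u^\omega$. So the Lipschitz constant of the first equation of \eqref{char} is $O((1+|\eta'|)^{-1-\nu})$, which is integrable. Gronwall's lemma gives $|w'-w^\omega|\leq CL'^{-\gamma}+o(1)$ beyond this ray, with $C$ independent of $L'$. Letting $L'\to\infty$ proves the convergence.

By Lemma \ref{L:incoming}, $c\leq u^\omega\leq1-\kappa/4<u_\flat$ for $\rho\leq L\theta$. All the assertions follow in this region. For $\rho\geq L\theta$, we have $|u|\leq C(1+L^{-\gamma}\theta^{-a})<u_\flat\theta^{-a}$ if $L$ is large.
\end{proof}

\subsection{End of the proof}
Assertion (2) of Theorem \ref{T:step} is now proved, and $W'=w'(\cdot,0)$ is uniformly close to $w^\omega(\cdot,0)$. It remains to bound the derivatives of $W'$. The difficulty is that the pulse crosses the zone $|u|\leq\frac1{10}$, where the derivatives of $f$ are not controlled.

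\EMPH{Step 1: propagation where $|u|\geq\frac1{10}$}
Consider a segment of an ingoing ray, after the window, on which $|u|\geq\frac1{10}$ and $r\gtrsim\ell$. Then $r\approx\rho$. By Lemma \ref{L:sup}, $|u|\approx R$, and so $|f^{(i)}(u)|\lesssim R^{p-i}$ for all $i$. Let
$$m_j=1+\max_{i\leq j}\ \ell^i|\partial_\xi^iw|/S.$$
We have $m_0\lesssim1$. By \eqref{deriv},
$$\ell^j|\partial_\xi^ju|\lesssim\frac\ell rS\,m_{j-1}\lesssim R\,m_{j-1}\qquad(j\geq1).$$
In the chain rule we use the first bound for one factor and the second for the others. This gives
$$\frac{\ell^j}S\big|\partial_\eta\partial_\xi^jw\big|\lesssim\ell R^{p-1}m_{j-1}^j,\qquad\int\ell R^{p-1}\,d\eta\lesssim\ell+(\theta/\ell)^\nu\lesssim1.$$
By induction, $m_j$ is bounded on the segment by a polynomial in its initial value.

\EMPH{Step 2: geometry of the zone $|u|\leq\frac1{10}$}
Let $x=(\xi_*-\xi)/r_1$ and $c_0=\tu(\xi_*,\xi_*)\geq\frac9{10}$. By Lemmas \ref{L:down} and \ref{L:sup}, in the region $\rho\approx r_1$ we have $w=w_\infty(x)+o(1)$ locally uniformly in $x>0$, where
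$$w_\infty(x)=c_0+P_*-\big(P_*^2+\omega^2C_\infty^2x^{-2\gamma}\big)^{1/2}.$$
Moreover $|w|\lesssim1+x^{-\gamma}$. Thus $u=\MMM w_\infty+o(1)$ and $z=w_\infty((\xi_*-\eta)/r_1)+o(1)$.

The function $w_\infty$ is increasing, and $x^\gamma(c_0-w_\infty)$ is decreasing. Let $x^\sharp$ be such that the mean of $w_\infty$ on $(0,x^\sharp)$ is $-\frac15$. Then $c_0-w_\infty(x^\sharp)\leq(1-\gamma)(c_0+\frac15)$. Since $\gamma\geq\frac25$, we obtain $w_\infty(x^\sharp)\geq\frac6{25}$. Put
$$\Omega=\big\{\xi\leq\xi_*,\ \eta\leq\xi_*-r_1x^\sharp,\ |u|\leq\tfrac1{10}\big\}.$$
In $\Omega$ we have $\rho\approx r_1$, because $u\geq\frac12$ when $\rho\geq Cr_1$. We also have $z\geq\frac15$ there. As $u$ is close to a mean of the strictly monotone function $w_\infty$, it follows that in $\Omega$
$$r\approx r_1,\qquad Q=z-u\approx1,\qquad P=u-w\approx S.$$
In particular $u$ decreases along both families of rays in $\Omega$. These rays enter $\Omega$ through the curve $u=\frac1{10}$, and satisfy $u>\frac1{10}$ before. The ingoing rays with $x\geq x^\sharp-c$ satisfy $u\geq\frac15$ all the way to the axis. The ingoing rays with $\ell\leq10\theta$ leave $\Omega$ through the curve $u=-\frac1{10}$, and satisfy $u<-\frac1{10}$ afterwards.

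\EMPH{Step 3: crossing this zone}
By Lemma \ref{L:down}(3) and Step 1, $m_{n+1}\leq\Lambda^C$ at the entrance of $\Omega$. The same bound holds on the ingoing rays with $x^\sharp-c\leq x\leq C$, as long as $r\gtrsim r_1$. Apply Lemma \ref{L:prop} to the latter rays and to their reflections, after rescaling lengths by $r_1$. We get $r_1^j|\partial_\eta^jz|\leq\Lambda^C$ at the entrance of $\Omega$, for $j\leq n+1$.

Now use \eqref{convert} and Lemma \ref{L:hodo} with $\ell'=\ell S\lesssim r_1$. This is a decreasing function of $\xi$, and \eqref{scales} holds by Step 2. Both $\tau$ and $\tau'$ are $O(r_1^2)$, since $|f|\leq1$ in the zone. Hence, on the rays with $\ell\leq10\theta$, the quantities $\ell^j\partial_\xi^jw/S$, $1\leq j\leq n+1$, change by $O(r_1^2\Lambda^C)=o(1)$ between the entrance and the exit of $\Omega$.

\EMPH{Step 4: conclusion}
Consider the rays with $\ell\leq10\theta$, that is $-2\leq\xi'\leq7$. By Lemma \ref{L:down}(3), they leave the window with $m_n\leq C$ and $m_{n+1}\leq\Lambda^C$. By Steps 1 and 3, bounds of this form persist as long as $r\gtrsim\theta$. For the remaining part near the axis we apply Lemma \ref{L:prop} in the new variables, where $u'\approx1$ and the nonlinearity is the pure power. We obtain
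$$\|W'\|_{C^n([0,7])}\leq C,\qquad\|W'\|_{C^{n+1}([0,7])}\leq\Lambda^C\leq H.$$
The first constant depends only on $\kappa$ and $\Pi$. We choose $B$ larger than this constant and than $\|1+\kappa W_1\|_{C^n}$.

Since $n>2$, Lemma \ref{L:sup} and interpolation give $\|W'-w^\omega(\cdot,0)\|_{C^2}=o(1)$. By Lemma \ref{L:incoming}, $W'$ satisfies \eqref{defW}. This completes the proof of Theorem \ref{T:step}, and hence of Theorem \ref{T:main}.
\qed

\end{document}
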